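\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\pslc}{\operatorname{PSL}_2\mathbb C}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Uniform control of motions of limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an algebraically convergent sequence of arbitrary Kleinian surface groups, we determine exactly where on the circle the Cannon--Thurston maps fail to converge uniformly. All such points lie over fixed points of accidental parabolics. Along a subsequence, the maps can be reparametrised to converge uniformly to a curve filling the limit set of the geometric limit. Both results follow from an estimate for Cannon--Thurston maps which is uniform over all Kleinian surface groups.
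\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Question 14 on Thurston's list \cite{Th2} concerns how the limit set of a Kleinian group moves as the group is deformed. For surface groups it can be made precise as follows. Let $S=\HH^2/G$ be an orientable hyperbolic surface of finite area. Let $\DD(S)$ be the space of discrete faithful representations $G\to\pslc$ which send parabolics to parabolics. By work of Mj \cite{Mj1,Mj3}, extending \cite{CT}, each $\rho\in\DD(S)$ has a Cannon--Thurston map $c_\rho$. This is a continuous equivariant map of $S^1=\partial\HH^2$ onto the limit set of $\rho(G)$. We write $c_n$ for $c_{\rho_n}$.

\begin{qn}
Suppose that $\rho_n\to\rho_\infty$ algebraically in $\DD(S)$.
\begin{enumerate}
\item Where does $c_n$ converge to $c_\infty$, and where is the convergence uniform?
\item When convergence to $c_\infty$ fails, do the curves $c_n$ have a limit at all?
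\end{enumerate}
\end{qn}

The earlier results concern the first part.
\begin{enumerate}
\item Mj and Series \cite{MS1,MS2} showed that strong convergence gives uniform convergence, for geometrically finite and for purely loxodromic groups; see \cite{Mj4,GW} for extensions. They proved pointwise convergence when the geometric limit is geometrically finite, and found that it fails in Brock's examples \cite{Br}.
\item Mj and Ohshika \cite[Theorems 1.2 and 1.4]{MO} settled pointwise convergence when every $\rho_n$ is quasi-Fuchsian. It fails exactly at those crown-tips which satisfy three conditions on the geometric limit and on the approach to it.
\end{enumerate}
In this paper we remove the quasi-Fuchsian hypothesis, pass from pointwise to uniform convergence, and answer the second part.

We need some terminology. An element $\rho(\gamma)$ is an {\bf accidental parabolic} if it is parabolic and $\gamma$ is not. The axis of $\gamma$ then covers a simple closed geodesic on $S$. Suppose this geodesic bounds the subsurface filled by the ending lamination of an adjacent end. As in \cite{MO}, the region of $\HH^2$ between the axis and the lifted lamination is a {\bf crown domain}, and its ideal vertices off the axis are {\bf crown-tips}.

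We say that $c_n\to c_\infty$ {\bf uniformly at} $\zeta$ if $c_n(\zeta_n)\to c_\infty(\zeta)$ whenever $\zeta_n\to\zeta$. Fix basepoints $x_0\in\HH^2$ and $o\in\HH^3$. We call $\zeta\in S^1$ an {\bf escape point} if, along some subsequence, there are $g_n\in G$ such that $g_nx_0\to\zeta$ while $\rho_n(g_n)$ stays bounded in $\pslc$. For $p\in\HH^3$, let $|x-y|_p$ be Euclidean distance in the closed ball model centred at $p$.

\begin{theorem}\label{main}
Let $\rho_n\to\rho_\infty$ be any algebraically convergent sequence in $\DD(S)$, and let $\zeta\in S^1$.
\begin{enumerate}
\item $c_n\to c_\infty$ uniformly at $\zeta$ if and only if $\zeta$ is not an escape point.
\item If $\zeta$ is an escape point, then $c_\infty(\zeta)$ is fixed by an accidental parabolic of $\rho_\infty$. In particular, $c_n(\zeta)\to c_\infty(\zeta)$ unless $\zeta$ is both a crown-tip and an escape point.
\item Among the fixed points of the elements $g\ne1$ with $d(o,\rho_n(g)o)\le L$, take one nearest to $\zeta$, and let $z_{n,L}$ be the corresponding fixed point of $\rho_n(g)$. Then $c_n(\zeta)\to c_\infty(\zeta)$ if and only if
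\[
\lim_{L\to\infty}\limsup_{n\to\infty}|z_{n,L}-c_\infty(\zeta)|_o=0 .
\]
\end{enumerate}
\end{theorem}

\begin{rmk}
Thus $(\rho,\zeta)\mapsto c_\rho(\zeta)$ is jointly continuous on $\DD(S)\times S^1$ wherever its value is not fixed by an accidental parabolic. The points left over are the ends of the axis and the crown-tips. Both kinds can be escape points: the first in the examples of Kerckhoff and Thurston \cite{KT}, and the second in Brock's examples, by \cite{MS2}.

The criterion in (3) applies at crown-tips too, but it is of a different kind from the three conditions of \cite{MO}. We do not translate it into those conditions, and we do not use the theorems proved in \cite{MO}.
\end{rmk}

The next theorem shows that the discontinuity is due to the parametrisation, once the algebraic limit is replaced by the geometric one.

\begin{theorem}\label{curves}
Let $\rho_n\in\DD(S)$, and suppose that $\rho_n(G)$ converges geometrically to a non-elementary Kleinian group $\Gamma$. After passing to a subsequence, the following hold.
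\begin{enumerate}
\item There are homeomorphisms $h_n$ of $S^1$ such that $c_n\circ h_n$ converges uniformly to a map of $S^1$ onto the limit set $\Lambda_\Gamma$.
\item The maps $c_n$ converge at every point of $S^1$.
\end{enumerate}
In particular, $\Lambda_\Gamma$ is connected and locally connected.
\end{theorem}

Here $\Gamma$ may be infinitely generated and may have wild ends. Both theorems rest on one estimate. Given $\rho$, write $\|g\|_p=d(p,\rho(g)p)$. Call $p$ {\bf $\mu$-thick} if $\|g\|_p\ge\mu$ for all $g\ne1$.

\begin{theorem}\label{uniform}
Given $\mu,\epsilon>0$, there is $L=L(S,\mu,\epsilon)$ with the following property. Let $\rho\in\DD(S)$, let $p$ be $\mu$-thick, and let $I\subset S^1$ be an open arc such that $c_\rho(I)$ has $|\cdot|_p$-diameter greater than $\epsilon$. Then $I$ contains a fixed point of some $g\ne1$ with $\|g\|_p\le L$.

Hence the number of pairwise disjoint such arcs is bounded in terms of $S$, $\mu$ and $\epsilon$.
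\end{theorem}

No bound is assumed on the geometry away from $p$. A related compactness theorem, for a class of sphere-filling curves which does not include all Cannon--Thurston maps, is due to Calegari and Loukidou \cite{CL}.

As in \cite{Mj1,MO}, our main tool is the model manifold of Minsky and Brock--Canary--Minsky \cite{Min,BCM}. The plan of projecting to a ladder in order to prove it quasi-convex is due to Mitra \cite{Mit}. The new ingredient is a growth estimate for the model, Proposition~\ref{growth}, which takes the place of the split geometry of \cite{Mj1}.

\section{Preliminaries}

\subsection{Some hyperbolic geometry}
A convex subset of $\HH^3$ at distance at least $D$ from $p$ has $|\cdot|_p$-diameter at most $4e^{-D}$. This applies to the sets $\{q:\|g\|_q\le K\}$, which are convex.

An isometry of complex length $l+i\theta$ moves a point at distance $R$ from its axis through a distance $t$ given by
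\begin{equation}\label{disp}
\sinh^2(t/2)=\sinh^2(l/2)\cosh^2R+\sin^2(\theta/2)\sinh^2R .
\end{equation}
If $p$ is $\mu$-thick, then the number of $g$ with $\|g\|_p\le L$ is bounded in terms of $\mu$ and $L$, by comparing volumes. We call this the {\bf packing bound}.

\begin{lemma}\label{drift}
Let $p$ be $\mu$-thick and $g\ne1$. Suppose that $q_0,\dots,q_m$ satisfy $\|g\|_{q_i}\le K$, $d(q_{i-1},q_i)\le K$ and $d(p,q_i)\ge D$. Then $|q_0-q_m|_p\le C(\mu,K)e^{-D/2}$.
\end{lemma}

\begin{proof}
Work in the ball centred at $p$. Let $z_1,z_2$ be the fixed points of $\rho(g)$ and $\theta$ its rotation angle. In the parabolic case put $z_1=z_2$ and $\theta=0$. Then
\[
\sinh^2(\|g\|_q/2)+\sin^2(\theta/2)=a\left(\frac{|q-z_1|\,|q-z_2|}{1-|q|^2}\right)^2
\]
for a constant $a$. For a loxodromic this follows from \eqref{disp}, since the fraction is proportional to $\cosh R$. For a parabolic it is the usual formula for the displacement along a horosphere.

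Putting $q=p$ gives $a\ge\sinh^2(\mu/2)$. Since $1-|q_i|^2\le4e^{-D}$, each $q_i$ is within $Ce^{-D/2}$ of $z_1$ or $z_2$. Consecutive points are within $Ce^{-D}$ of each other. So if the sequence passes from near $z_1$ to near $z_2$, then $|z_1-z_2|\le3Ce^{-D/2}$. The lemma follows.
\end{proof}

\begin{lemma}\label{centre}
Let $g_1,g_2,g_3\in G$ be pairwise non-commuting, with $\|g_i\|_q\le K$, and let $z_i$ be a fixed point of $\rho(g_i)$. Then the $z_i$ are distinct, and the centre of the ideal triangle $z_1z_2z_3$ is within $C(K)$ of $q$.
\end{lemma}

\begin{proof}
Normalise so that $q=o$. Each pair $\rho(g_i),\rho(g_j)$ freely generates a discrete group. By \cite{Jo}, such pairs with displacements at most $K$ form a compact set. In each pair the two elements have no common fixed point, so $|z_i-z_j|_q$ is bounded below.
\end{proof}

\subsection{Cannon--Thurston maps}
Let $\Fix\subset S^1$ be the countable dense set of fixed points of non-trivial elements of $G$. The map $c_\rho$ sends the attracting (or unique) fixed point of $g$ to that of $\rho(g)$. Hence
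\begin{equation}\label{fix}
\rho\mapsto c_\rho(\xi)\ \text{ is continuous on $\DD(S)$ for each }\xi\in\Fix .
\end{equation}
We use one case of Mj's description of the fibres of $c_\rho$.

\begin{theorem}[\cite{Mj2,Mj3}; see {\cite[Theorem 2.3]{MO}}]\label{fibre}
Let $w$ be the fixed point of an accidental parabolic $\rho(\gamma)$. Then $c_\rho^{-1}(w)$ consists of the ends of the axis of $\gamma$ and the tips of the crown domains along that axis.
\end{theorem}

\subsection{Algebraic and geometric limits}\label{limits}
An algebraically convergent sequence in $\DD(S)$ has a subsequence whose images converge geometrically to a Kleinian group $\Gamma$ containing $G_\infty=\rho_\infty(G)$ \cite{JM}.

Whenever $\rho_n(G)$ converges geometrically to a discrete group $\Gamma$, there is $\mu>0$ such that $o$ is $\mu$-thick for every $\rho_n$. Otherwise, taking powers of elements with small displacement, we would find elements of $\Gamma$ moving $o$ by arbitrarily small positive amounts. This has three consequences:
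\begin{itemize}
\item $\Gamma$ is torsion-free;
\item a point which is $\nu$-thick for $\Gamma$ is $\nu/2$-thick for $\rho_n$ when $n$ is large;
\item if $\rho_n\to\rho_\infty$ and $\rho_n(g_n)\to\rho_\infty(g)$, then $g_n=g$ for large $n$.
\end{itemize}

We shall use the density of quasi-Fuchsian representations in $\DD(S)$ \cite{BCM}. We also need the following standard consequence of tameness and the covering theorem.

\begin{theorem}[\cite{Bon,Th1,Can,AC}]\label{cover}
Each geometrically infinite end of the non-cuspidal part of $\HH^3/G_\infty$ has a neighbourhood on which the covering $\HH^3/G_\infty\to\HH^3/\Gamma$ is injective.
\end{theorem}

\subsection{The model manifold}
The next statement collects what we need from Minsky's construction \cite[\S\S3.4, 5, 8 and the Short Curve Theorem]{Min}. It is carried into the hyperbolic manifold by the Bilipschitz Model Theorem of \cite{BCM}. There is a summary in \cite[\S2]{BBCM}.

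\begin{theorem}
Suppose that $S$ is not a thrice-punctured sphere. Let $\rho\in\DD(S)$ and $N=\HH^3/\rho(G)$. There are pants decompositions $P_j$ of $S$, indexed by an interval of $\mathbb Z$, and a submanifold $M\subset N$ divided into blocks and tubes, with the properties below. All bounds depend only on $S$, and all inclusions are compatible with $\rho$.
\begin{enumerate}[{\rm(M1)}]
\item $P_j$ is obtained from $P_{j-1}$ by an elementary move, which replaces a curve $v_j$ by a curve $v_j'$ inside a one-holed torus or four-holed sphere $X_j$. The indices $j$ for which $P_j$ contains a given curve form an interval.
\item There is one internal block $B_j$ for each move. It is a copy of $X_j\times[-1,1]$ with trenches along $v_j$ and $v_j'$, uniformly bi-Lipschitz to one of two standard blocks. There are also boundedly many upper and lower boundary blocks. Each consists of boundedly many thickened pairs of pants, uniformly bi-Lipschitz to a standard one, and of collars of bounded thickness lying along tubes.
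\item Blocks are glued along three-holed spheres $F_Q$, one for each pair of pants $Q$ occurring in some $P_j$. The surface $F_Q$ joins the block of the move creating $Q$ to the block of the move destroying it. A lower or upper boundary block takes the place of a missing move.
\item There is one tube $U_v$ for each puncture $v$ and each curve $v$ occurring in some $P_j$. Every point of $U_v$ lies on a loop in $U_v$ of bounded length representing $v$. The boundary $\partial U_v$ is a cyclic or linear chain of annuli lying on blocks, and consecutive annuli meet on the boundary of some $F_Q$. Each block carries boundedly many annuli.
\item There is $\epsilon_0>0$ such that every primitive class of translation length less than $\epsilon_0$ is one of these $v$. Its tube is its Margulis tube or cusp neighbourhood, for a fixed Margulis constant. Every other tube has bounded diameter and boundedly many annuli.
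\item There is a uniformly Lipschitz deformation retraction of $N$ onto $M$. Each component of $N\setminus M$ is adjacent to a single boundary block.
\end{enumerate}
\end{theorem}

\subsection{Scheme of the proof}
\begin{enumerate}
\item In Section~\ref{sgrowth} we show that at most $Ce^{3r/4}$ blocks lie within distance $r$ of a thick point. What matters is that the exponent is less than $1$, since a bounded set at distance $r$ has visual size about $e^{-r}$.
\item In Section~\ref{sladder} we deduce Theorem~\ref{uniform}.
\item In Section~\ref{scrit} we prove Theorem~\ref{curves} and parts (1) and (3) of Theorem~\ref{main}.
\item In Section~\ref{slocate} we prove part (2).
\end{enumerate}

Theorem~\ref{uniform} for a subgroup of finite index implies it for $G$, so we may assume that $S$ is not a thrice-punctured sphere. We may also take $\mu$ so small that the $\mu$-thin part of $N$ lies in the tubes. In Sections~\ref{sgrowth} and \ref{sladder}, $\rho$ is fixed and $C$ denotes various constants depending only on $S$ and $\mu$.

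\section{Growth of the model manifold}\label{sgrowth}

In this section we add each component of $N\setminus M$ to the adjacent boundary block. Let $\BB$ be the graph whose vertices are the blocks and whose edges are the surfaces $F_Q$. Put $\kappa=|\chi(S)|$. We begin with a crude form of the Volume Growth Theorem of \cite{BCM}.

\begin{lemma}\label{poly}
A ball of radius $r$ in $\BB$ has at most $(2r+1)^\kappa$ vertices.
\end{lemma}

\begin{proof}
Order the blocks by listing the lower boundary blocks, then the $B_j$, then the upper boundary blocks. By (M1) and (M3), each cut of this order is crossed by at most $\kappa$ edges. We prove the bound for all ordered graphs with this property, by induction on $\kappa$. The case $\kappa=0$ is clear.

The subgraph spanned by a ball is finite. It contains a path of length at most $2r$ from its first vertex to its last, passing through the centre. Delete the edges of this path. Each cut of the remaining graph is crossed by at most $\kappa-1$ edges. In that graph every vertex is within distance $r$ of one of the at most $2r+1$ vertices of the path. The induction hypothesis now gives the bound.
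\end{proof}

Geodesics in $N$ take short cuts through the tubes, so growth in $N$ can be exponential. We bound its rate.

\begin{proposition}\label{growth}
If $x\in N$ is $\mu$-thick, then $\sum_B e^{-7d(x,B)/8}\le C$, where the sum is over all blocks.
\end{proposition}

\begin{proof}
The point $x$ is at bounded distance from a block, so we may assume that it lies in a block $B^0$. It suffices to show that, for each integer $r\ge1$, at most $Ce^{3r/4}$ blocks lie within distance $r-1$ of $x$.

\smallskip\noindent{\bf Coding a geodesic.}
Consider a geodesic segment of length $t$ in a Margulis tube or cusp neighbourhood, with both ends on the boundary. Its ends are joined on the boundary by a path of length at most $\pi\sinh(t/2)$. For a tube of radius $R$ this follows from \eqref{disp} with $|\theta|\le\pi$, since the path has length $(l^2\cosh^2R+\theta^2\sinh^2R)^{1/2}$. For a cusp the length is $2\sinh(t/2)$. The annuli on internal blocks have width bounded below, so the path meets at most $Ce^{t/2}$ annuli. Together with (M2) and (M5), this also shows that blocks within distance $1$ of each other in $N$ are at bounded distance in $\BB$.

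For an integer $n\ge1$, a \emph{step of weight $n$} consists of crossing at most $C_0$ edges of $\BB$ and then moving by at most $C_0e^{n/2}$ annuli along the boundary of an adjacent tube. From a given block, such a step has at most $C_1e^{n/2}$ outcomes, all within distance $C_1e^{n/2}$ in $\BB$.

Take a shortest path from $x$ to a block $B$, of length at most $r-1$, and mark its ends. After each marked point, starting from $x$, mark the first point which is at least $1$ further along and lies in a block. An arc of length $t$ between consecutive marks consists of an arc of length at most $1$ joining two blocks, followed by at most one passage through a tube. If $C_0$ is large enough, it gives a step of weight $\max(1,\lfloor t\rfloor)$. Thus $B$ is reached from $B^0$ by a walk of total weight at most $r$.

\smallskip\noindent{\bf Choosing a scale.}
Fix an integer $A\ge2$. The intervals $(A^s,A^{s+1}]$ with $0\le s<A$ are disjoint. So for each walk there is $H=A^s$ such that the weights lying in $(H,AH]$ add up to at most $r/A$. Call a step \emph{long} if its weight exceeds $H$. At most $r/(AH)$ steps have weight in $(H,AH]$, and at most $r/(AH)$ have larger weight. Hence the number $m$ of long steps satisfies
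\begin{equation}\label{few}
mH\le 2r/A .
\end{equation}

\smallskip\noindent{\bf Counting.}
Fix $H$ and $m$. Record the weights of the long steps, and the total weights $r_0,\dots,r_m\ge0$ of the runs of other steps before, between and after them. The number of possible records is at most
\[
\binom{r+2m+1}{2m+1}\le A^{2m+1}(1+1/A)^{r+2m+1}\le(2A)^{2m+1}e^{r/A}.
\]
For a given record, the long steps contribute at most $C_1^me^{r/2}$ choices. By Lemma~\ref{poly}, the $i$-th run has at most
\[
(2C_1r_ie^{H/2}+1)^\kappa\le(2C_1Ae^{H/2}e^{r_i/A})^\kappa
\]
outcomes. Multiply these bounds, and use \eqref{few}, $H\le A^A$ and $\sum r_i\le r$. The number of endpoints is then at most
\[
C(A)\exp\Bigl(\frac r2+C_2\frac{\log A}{A}\,r\Bigr),
\]
where $C_2$ does not depend on $A$. There are at most $A(r+1)$ pairs $(H,m)$. Taking $A$ large completes the proof.
\end{proof}

Put $d_j=d(x,B_j\cup U_{v_j}\cup U_{v_j'})$. Since $x$ is thick, each tube $U$ is adjacent to a block $B$ with $d(x,B)\le d(x,U)+C$. Each block is adjacent to boundedly many tubes. By (M1), a curve occurs at most once as $v_j$ and at most once as $v_j'$. Proposition~\ref{growth} therefore gives
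\begin{equation}\label{sum}
\sum_j e^{-7d_j/8}\le C .
\end{equation}

\section{The uniform estimate}\label{sladder}

\noindent{\bf Idea of proof of Theorem~\ref{uniform}.}
We turn the $P_j$ into a sequence of ideal triangulations of $\HH^2$. The ladder of an arc $I$ consists of the lifted tubes having a fixed point in $I$. In each triangulation, a point outside $I$ projects to a triangle with a vertex in $I$. As we run through the triangulations, this triangle moves at most twice for each block. By \eqref{sum}, its total motion looks small from any thick point far from the ladder. So the projection is visually well defined and contracting, and this makes the ladder quasi-convex at thick points.

\subsection{Levels and triangles}
Write $c=c_\rho$, and realise each $P_j$ by geodesics on $S$. Divide each pair of pants into two ideal triangles, each with one spike at each of the three ends. A spike either runs into a cusp or spirals onto a boundary geodesic in the direction of the boundary orientation. This gives a maximal lamination $\lambda_j$.

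On the surface underlying each of the two standard blocks, fix an ideal triangulation with no closed leaf in its interior and with spikes obeying the same rule. Let $\lambda_{j-1/2}$ be given by this triangulation on $X_j$, and by $\lambda_j$ elsewhere.

Lift these laminations to $\HH^2$, keeping the notation, and call the lifts {\bf levels}. A leaf is {\bf closed} if it covers a closed geodesic. Every other leaf is isolated and is a side of two triangles. Two triangles {\bf overlap} if their interiors meet.

Let $\GG$ be the graph whose edges are the leaves of all the levels, and whose vertex set $V\subset\Fix$ consists of their endpoints. For $u\in V$, let $g_u$ generate the stabiliser of $u$ in $G$. The triangles of one level having $u$ as a vertex form a {\bf fan}, in which consecutive triangles share a side. For a triangle $\Delta$, let $\Delta^*\in\HH^3$ be the centre of the ideal triangle spanned by the images of its vertices under $c$. This is defined by Lemma~\ref{centre}. Put
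\[
T(u)=\{q\in\HH^3:\|g_u\|_q\le K\},
\]
where $K=K(S)$ is large. By (M4), every geodesic ray to $c(u)$ eventually lies in $T(u)$.

\begin{lemma}\label{local}
For suitable $K$ and a suitable integer $C$, the following hold.
\begin{enumerate}[{\rm(a)}]
\item $T(u)$ contains the lifted tube stabilised by $g_u$ and lies in its $C$-neighbourhood. If $u$ is a vertex of $\Delta$, then $\Delta^*\in T(u)$.
\item If two triangles of one level share a side, their centres are at most $C$ apart.
\item Let $\Delta_1$ be a triangle of $\lambda_{j-1}$ or $\lambda_j$ in a lift of $X_j$, and let $\Delta_2$ be a triangle of $\lambda_{j-1/2}$ overlapping it. Then $\Delta_1^*$ projects to within $C$ of $B_j$. Either $d(\Delta_1^*,\Delta_2^*)\le C$, or there are $k\in\mathbb Z$ and a vertex $u$ of $\Delta_1$, with $g_u$ representing $v_j$ or $v_j'$, such that:
\begin{itemize}
\item $d(\rho(g_u)^k\Delta_1^*,\Delta_2^*)\le C$;
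\item if vertices $y_1$ of $\Delta_1$ and $y_2$ of $\Delta_2$ lie strictly on the same side of the axis of $g_u$, then $y_2$ lies between $g_u^{k-C}y_1$ and $g_u^{k+C}y_1$.
\end{itemize}
\end{enumerate}
\end{lemma}

\begin{proof}
The lifted tube lies in $T(u)$ by (M4). Conversely, move a point of $T(u)$ towards the axis or parabolic fixed point of $\rho(g_u)$. By \eqref{disp}, within bounded distance it reaches either the axis or the thin component belonging to $g_u$. By (M5) it is then at bounded distance from the lifted tube.

By (M2), each lift of $B_j$ or $F_Q$ contains a point $q$ at which a standard generating set of its stabiliser has bounded displacement. For a given triangle in the standard picture, the three elements $g_u$ are fixed words in these generators. By Lemma~\ref{centre}, its centre is at bounded distance from $q$. There are finitely many triangles and adjacent pairs up to the stabiliser. This proves the rest of (a), part (b), and the first assertion of (c).

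For the rest of (c), it is enough to consider finitely many triangles $\Delta_1$ in the standard picture. Replace the boundary components of $X_j$ by cusps. This does not change which triangles overlap, because all spikes at a lifted boundary component tend to the same endpoint. The triangulation $\lambda_{j-1/2}$ of the cusped surface is locally finite in the universal cover.

The compact part of $\Delta_1$ meets finitely many of its triangles, and so does each spike running into a cusp. Any other spike ends at a vertex $u$ as in the statement and stays at bounded distance from the axis of $g_u$. It therefore meets finitely many $\langle g_u\rangle$-orbits of triangles. So either $\Delta_2$ or some $g_u^{-k}\Delta_2$ belongs to a fixed finite list, and (c) follows.
\end{proof}

\begin{lemma}\label{graph}
For $u,u'\in V$ we have $d_\GG(u,u')\le C\bigl(d(T(u),T(u'))+1\bigr)$.
\end{lemma}

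\begin{proof}
By Lemma~\ref{local}(a) and (M6), it is enough to consider a path of length $r$ in the lift of $M$ joining the two lifted tubes. Enlarge each tube by the collars lying along it. The rest of $M$ consists of standard pieces, namely internal blocks and thickened pairs of pants.

These pieces have uniformly bounded geometry. So the path can be replaced by a concatenation of at most $C(r+1)$ paths of two kinds. One kind lies in a single lifted tube. The other has length at most $C$ and joins two lifted tubes within a single lifted piece.

A lifted tube corresponds to one vertex of $\GG$ or to two adjacent ones. For a path of the second kind, there are finitely many possibilities for the pair of tubes in the standard picture, up to the stabiliser of the piece. The relevant leaves are those of $\lambda_{j-1},\lambda_{j-1/2},\lambda_j$ in the closure of the lift of $X_j$, or those in the closure of the lift of $Q$. They span a connected subgraph of $\GG$. Hence each path of the second kind accounts for a bounded distance in $\GG$.
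\end{proof}

\subsection{Projecting to the ladder}
Let $I$ be an open arc whose endpoints $a,b$ are distinct and not in $V$. Let $I'$ be the complementary open arc, with a linear order. Call $u\in V$ {\bf inner} if $g_u$ has a fixed point in $I$, and {\bf outer} otherwise. The {\bf ladder} of $I$ is
\[
\LL=\bigcup_{u\text{ inner}}T(u).
\]
By Lemma~\ref{local}(a), $\Delta^*\in\LL$ whenever $\Delta$ has a vertex in $I$. A triangle {\bf faces} $\xi\in I'$ if it has one vertex in $I$ and two vertices $u_1,u_2\in I'$ with $u_1\le\xi<u_2$.

\begin{lemma}\label{face}
Suppose that $\xi\in I'$ is not an inner vertex. Then any two triangles facing $\xi$ overlap, and each level $\lambda_t$ has exactly one triangle $\Delta_t(\xi)$ facing $\xi$.
\end{lemma}

\begin{proof}
Given two triangles facing $\xi$, take $\xi'$ slightly greater than $\xi$. For each triangle, the points $a,b,\xi'$ lie in three different complementary arcs of its vertex set. If the triangles did not overlap, the vertices of the second would lie in the closure of one complementary arc of the first. Two of the three points would then lie in the same complementary arc of the second, a contradiction. This also proves uniqueness.

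For existence, consider the leaves of $\lambda_t$ which cross the geodesic $ab$. They form a closed, linearly ordered family. Since no leaf ends at $a$ or $b$, they shrink to $a$ and to $b$ at the two ends of the family. Their endpoints in $I'$ vary monotonically, so there is a last leaf whose endpoint in $I'$ is at most $\xi$.

If this leaf were a limit of later ones, it would be closed and would end at $\xi$, making $\xi$ inner. So it has a successor. The two leaves are sides of a triangle facing $\xi$.
\end{proof}

\begin{proposition}\label{contract}
Let $p$ be $\mu$-thick and put $D=d(p,\LL)$. For inner vertices $u,u'$,
\[
|c(u)-c(u')|_p\le Ce^{-D/16}\,d_\GG(u,u').
\]
\end{proposition}

\begin{proof}
Call two points \emph{close} if their $|\cdot|_p$-distance is at most $Ce^{-D/16}$. If $u$ is inner, then $T(u)$ is convex and at distance at least $D$ from $p$. So any two points of its closure are close.

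Fix a level $\lambda_{t_0}$. Put $\Psi(u)=c(u)$ if $u$ is inner, and $\Psi(u)=\Delta_{t_0}(u)^*$ if $u$ is outer. It suffices to show that $\Psi$ sends adjacent vertices of $\GG$ to close points.

\smallskip\noindent{\bf Step 1: changing the level.}
\emph{If $\xi$ is outer, then $\Delta_t(\xi)^*$ is close to $\Psi(\xi)$ for every $t$.}

Let $\Delta_1$ be $\Delta_{j-1}(\xi)$ or $\Delta_j(\xi)$, and let $\Delta_2=\Delta_{j-1/2}(\xi)$. Define $d_j$ using the image $x$ of $p$ in $N$. We claim that
\begin{equation}\label{onestep}
|\Delta_1^*-\Delta_2^*|_p\le C\min(e^{-D/2},e^{-d_j}).
\end{equation}
We may assume that $\Delta_1\ne\Delta_2$. By Lemma~\ref{face}, the triangles then overlap inside a lift of $X_j$, and Lemma~\ref{local}(c) applies. Both centres lie in $\LL$. If they are at most $C$ apart, \eqref{onestep} holds because they are at distance at least $\max(D,d_j)-C$ from $p$.

Otherwise take $u$ and $k$ as in that lemma. Both centres lie within $C$ of the convex set $T(u)$, and $d(p,T(u))\ge d_j-C$. This gives the bound $Ce^{-d_j}$. If $u$ is inner, it also gives the bound $Ce^{-D}$.

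If $u$ is outer, then $I$ lies on one side of the axis of $g_u$. It contains a vertex $y_1$ of $\Delta_1$ and a vertex $y_2$ of $\Delta_2$. Hence it contains $g_u^iy_1$ for all $i$ between $0$ and some $k'$ with $|k-k'|\le C$. For these $i$, the points $\rho(g_u)^i\Delta_1^*$ lie in $\LL\cap T(u)$. Lemma~\ref{drift} now gives the bound $Ce^{-D/2}$. This proves \eqref{onestep}.

The right side of \eqref{onestep} is at most $Ce^{-D/16}e^{-7d_j/8}$. Summing over $j$ and using \eqref{sum} completes Step 1.

\smallskip\noindent{\bf Step 2: moving in a fan.}
\emph{If a triangle $\Delta$ of $\lambda_t$ has a vertex $y\in I$, then $\Delta^*$ is close to $\Psi(u)$ for each vertex $u$ of $\Delta$.}

If $u$ is inner, both points lie in the closure of $T(u)$. Suppose that $u$ is outer. The leaf $uy$ crosses no side of $\Delta_t(u)$, so $u$ is a vertex of $\Delta_t(u)$. Thus $\Delta$ and $\Delta_t(u)$ belong to the fan at $u$. Both have a vertex in $I$, and hence so does each triangle between them.

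The centres of all these triangles lie in $\LL\cap T(u)$. By Lemmas~\ref{local}(b) and \ref{drift}, $\Delta^*$ is close to $\Delta_t(u)^*$. Now apply Step 1.

\smallskip\noindent{\bf Step 3: crossing an edge.}
Let $uu'$ be a leaf of $\lambda_t$. Suppose first that it has an endpoint in $I$. If it is closed, then $\Psi(u)$ and $\Psi(u')$ both lie in the closure of $T(u)\subset\LL$. If not, it is a side of a triangle, and Step 2 applies.

Now suppose that $u<u'$ in $I'$. Choose $\xi\notin V$ between them, and let $u_1<u_2$ be the vertices of $\Delta=\Delta_t(\xi)$ in $I'$. Since leaves of $\lambda_t$ do not cross, $u_1\le u<u'\le u_2$.

If $u=u_1$, then $\Psi(u)$ is close to $\Delta^*$ by Step 2. Otherwise $u$ is outer, because either $g_u$ is parabolic in $G$, or its axis is a leaf of $\lambda_t$ and cannot cross $u_1u_2$. Then $\Delta=\Delta_t(u)$, and $\Psi(u)$ is close to $\Delta^*$ by Step 1. The same reasoning applies to $u'$.
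\end{proof}

\subsection{Quasi-convexity of the ladder}

\begin{proposition}\label{qc}
If a geodesic segment has both ends in $\LL$, then each of its $\mu$-thick points is within distance $C$ of $\LL$.
\end{proposition}

\begin{proof}
Among the $\mu$-thick points of the segment, let $p$ maximise $D=d(p,\LL)$. From $p$, travel in each direction for a distance $2D$, and then continue to the first $\mu$-thick point. Stop sooner if the end of the segment is reached. Call the stopping points $q_-$ and $q_+$.

Choose inner vertices $u_\pm$ with $d(q_\pm,T(u_\pm))\le D$, and with $q_\pm\in T(u_\pm)$ if $q_\pm$ is an end of the segment. Any part of $[p,q_\pm]$ beyond distance $2D$ lies in the closure of one thin component, and hence in a single set $T(y)$. At most three applications of Lemma~\ref{graph} give $d_\GG(u_-,u_+)\le C(D+1)$. By Proposition~\ref{contract},
\[
|c(u_-)-c(u_+)|_p\le C(D+1)e^{-D/16}.
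\]

Both $T(u_\pm)$ and a shortest segment from $q_\pm$ to it are at distance at least $D$ from $p$. So $|q_\pm-c(u_\pm)|_p\le8e^{-D}$. The points $q_\pm$ lie in opposite directions from $p$, at distance at least $D$. Therefore
\[
2\tanh(D/2)\le16e^{-D}+C(D+1)e^{-D/16},
\]
which bounds $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Shrink $I$ slightly so that its endpoints are distinct and not in $V$. Since $V$ is dense, there are $u,u'\in V\cap I$ with $|c(u)-c(u')|_p>\epsilon$. The geodesic joining $c(u)$ to $c(u')$ contains a point $p'$ within distance $R=R(\epsilon)$ of $p$.

The point $p'$ is $\mu'$-thick for some $\mu'=\mu'(\mu,\epsilon)$. Indeed, if $g\ne1$ and $\|g\|_{p'}\le1/k$, then $g,\dots,g^k$ all move $p$ by at most $2R+1$, and the packing bound limits $k$.

The two ends of the geodesic lie eventually in $T(u)$ and $T(u')$. Proposition~\ref{qc}, applied with $\mu'$, gives an inner vertex $y$ with $d(p',T(y))\le C'(S,\mu')$. Then $g_y$ has a fixed point in $I$, and $\|g_y\|_p\le K+2C'+2R$. The last assertion of the theorem follows from the packing bound.
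\end{proof}

\section{Reparametrisation and the criteria for convergence}\label{scrit}

By \S\ref{limits}, we may fix $\mu$ such that $o$ is $\mu$-thick for every $\rho_n$.

\begin{proof}[Proof of Theorem~\ref{curves}]
We reparametrise by the method of Aizenman and Burchard \cite{AB}. By Theorem~\ref{uniform} and the packing bound, for each $n$ and $k$ the circle can be cut into at most $N_k$ arcs whose $c_n$-images have diameter at most $1/k$. Here $N_k$ does not depend on $n$.

Let $\nu_{n,k}$ be the probability measure which gives these arcs equal mass and is proportional to length on each. The measure $\sum_{k\ge1}2^{-k}\nu_{n,k}$ has full support and no atoms. So it is the image of normalised length under an orientation-preserving homeomorphism $h_n$.

An arc of length less than $2^{-k}/N_k$ is sent by $h_n$ into two adjacent arcs of the $k$-th partition. Its image under $c_n\circ h_n$ therefore has diameter at most $2/k$. By the Arzel\`a--Ascoli theorem, a subsequence of $c_n\circ h_n$ converges uniformly to a map $\hat c$. By Helly's selection theorem, we may also assume that $h_n^{-1}$ converges pointwise. Then so does $c_n=(c_n\circ h_n)\circ h_n^{-1}$.

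It remains to identify $\hat c(S^1)$, which is the Hausdorff limit of the sets $c_n(S^1)$. Each loxodromic fixed point of $\Gamma$ is a limit of fixed points of elements of $\rho_n(G)$, so $\Lambda_\Gamma\subset\hat c(S^1)$. Conversely, given $\epsilon$, Theorem~\ref{uniform} provides $L$ such that every point of $c_n(S^1)$ is within $\epsilon$ of a fixed point of a non-trivial element moving $o$ by at most $L$. Such fixed points accumulate only at fixed points of non-trivial elements of $\Gamma$. Hence $\hat c(S^1)\subset\Lambda_\Gamma$.

Finally, a continuous image of the circle in $S^2$ is connected and locally connected.
\end{proof}

From now on, $\rho_n\to\rho_\infty$ algebraically.

\begin{lemma}\label{arcs}
Suppose that $\zeta_n\to\zeta$ and $c_n(\zeta_n)\to z\ne c_\infty(\zeta)$. Then there are open arcs $I_n$, shrinking to $\zeta$ and not containing $\zeta$, whose endpoints have $c_n$-images converging to $z$ and $c_\infty(\zeta)$. If $g_n\ne1$ has a fixed point in $I_n$, then $(g_n)$ has no constant subsequence.
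\end{lemma}

\begin{proof}
By \eqref{fix}, we can choose $\xi_n^\pm\in\Fix$ tending to $\zeta$ from the two sides so slowly that $\zeta_n$ lies between them and $c_n(\xi_n^\pm)\to c_\infty(\zeta)$. One of the open arcs $(\xi_n^-,\zeta_n)$ and $(\zeta_n,\xi_n^+)$ omits $\zeta$; call it $I_n$. Any given point lies in only finitely many $I_n$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, parts (1) and (3)]
Suppose that $\zeta$ is an escape point. Along a subsequence we have $g_nx_0\to\zeta$, $g_n^{-1}x_0\to\zeta'$ and $\rho_n(g_n)\to\hat g$. For $\xi\in\Fix\setminus\{\zeta'\}$ we get $g_n\xi\to\zeta$ and $c_n(g_n\xi)\to\hat g\,c_\infty(\xi)$. We can choose $\xi$ so that this limit is not $c_\infty(\zeta)$. So the convergence is not uniform at $\zeta$.

Conversely, suppose that the convergence is not uniform at $\zeta$. Along a subsequence, Lemma~\ref{arcs} and Theorem~\ref{uniform} give distinct elements $g_n$ with $\rho_n(g_n)$ bounded and with fixed points $\xi_n\to\zeta$. We may assume that $g_nx_0\to\alpha$ and $g_n^{-1}x_0\to\beta$ in $S^1$. If $\beta\ne\zeta$, then $\xi_n=g_n\xi_n\to\alpha$, so $\alpha=\zeta$. Thus either $(g_n)$ or $(g_n^{-1})$ shows that $\zeta$ is an escape point. This proves (1).

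For (3), apply Theorem~\ref{uniform} to the open arc between $\zeta$ and the chosen fixed point. It gives $|c_n(\zeta)-z_{n,L}|_o\le\epsilon$ for all $n$, once $L$ is large enough.
\end{proof}

\begin{rmk}
By \S\ref{limits}, there are no escape points exactly when the convergence is strong. So (1) contains the equivalence of strong and uniform convergence for surface groups \cite{MS1,MS2,Mj4}, with no restriction on parabolics.
\end{rmk}

\section{Uniform convergence away from accidental parabolics}\label{slocate}

Pass to any subsequence along which $\rho_n(G)$ converges geometrically to a group $\Gamma$ and the graphs of the $c_n$ converge to a closed set $Z\subset S^1\times S^2$ in the Hausdorff topology. The set $Z$ is invariant under $(\zeta,z)\mapsto(g\zeta,\rho_\infty(g)z)$. Put $N_\infty=\HH^3/G_\infty$. We shall prove the following.

\begin{proposition}\label{accidental}
If $(\zeta,z)\in Z$ and $z\ne w=c_\infty(\zeta)$, then $w$ is fixed by an accidental parabolic of $\rho_\infty$.
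\end{proposition}

In view of Theorem~\ref{main}(1), this gives the first assertion of Theorem~\ref{main}(2). The second assertion follows from Theorem~\ref{fibre}, since $c_n\to c_\infty$ at the ends of an axis by \eqref{fix}.

\begin{lemma}\label{finite}
For each $\epsilon>0$, only finitely many $\zeta$ admit $(\zeta,z)\in Z$ with $|z-c_\infty(\zeta)|_o>\epsilon$.
\end{lemma}

\begin{proof}
For finitely many such points, the arcs given by Lemma~\ref{arcs} are pairwise disjoint when $n$ is large. Theorem~\ref{uniform} bounds their number.
\end{proof}

\begin{lemma}\label{bounded}
Fix $\epsilon>0$. Consider the points $p\in\HH^3$ such that:
\begin{itemize}
\item $p$ is $\epsilon$-thick for $\rho_\infty$;
\item $p$ is within distance $1$ of the convex hull of $c_\infty(S^1)$;
\item $|z-c_\infty(\zeta)|_p>\epsilon$ for some $(\zeta,z)\in Z$.
\end{itemize}
These points project to a bounded subset of $N_\infty$.
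\end{lemma}

\begin{proof}
We first find $\hat g\in\Gamma\setminus G_\infty$ moving $p$ by at most $L=L(S,\epsilon)$. This is immediate if $p$ is not $\epsilon$-thick for $\Gamma$. Otherwise $p$ is $\epsilon/2$-thick for $\rho_n$ when $n$ is large. Apply Theorem~\ref{uniform} at $p$ to the arcs of Lemma~\ref{arcs}. We get elements $g_n$ with no constant subsequence such that $\rho_n(g_n)$ moves $p$ by at most $L$. By \S\ref{limits}, any accumulation point $\hat g$ of $\rho_n(g_n)$ lies in $\Gamma\setminus G_\infty$.

Choose the cusp neighbourhoods of $N_\infty$ at distance more than $L$ from its $\epsilon$-thick part. If the lemma fails, a sequence of these points goes out an end of the non-cuspidal part. The end is geometrically infinite, because the points stay near the convex core. The images of $p$ and $\hat gp$ are then distinct points far out in this end, with the same image in $\HH^3/\Gamma$. This contradicts Theorem~\ref{cover}.
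\end{proof}

To prove Proposition~\ref{accidental}, we exclude two cases.

\subsection{Case I: $w$ is not a parabolic fixed point}
We claim that the geodesic from $z$ to $w$ contains points $p_k\to w$ which project to a bounded subset of $N_\infty$. This is clear if $w$ is a loxodromic fixed point of $G_\infty$. If it is not, the geodesic does not remain in one thin component as it approaches $w$. It therefore contains uniformly thick points tending to $w$, and Lemma~\ref{bounded} applies to them.

Choose distinct $g_k\in G$ with $\rho_\infty(g_k)p_k$ bounded. Then $|\rho_\infty(g_k)z-c_\infty(g_k\zeta)|_o$ is bounded below. By Lemma~\ref{finite}, $g_k\zeta$ takes finitely many values. So $\zeta$ is fixed by some $h\ne1$, and $\rho_\infty(h)$ is loxodromic. Replacing $h$ by its inverse if necessary, we may assume that $\zeta$ and $w$ are attracting.

Choose closed discs $W'\subset\operatorname{int}W$ about $w$, with $z\notin W$, each mapped into its own interior by $\rho_\infty(h)$. The same then holds for $\rho_n(h)$ when $n$ is large. Take $\zeta_n\to\zeta$ with $c_n(\zeta_n)\to z$. Since $c_n(\zeta)\to w$, we may assume that all the $\zeta_n$ lie strictly on one side of $\zeta$. Pick $\xi\in\Fix$ near $\zeta$ on that side with $c_\infty(\xi)\in\operatorname{int}W'$, and put $J=[\xi,h\xi]$.

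We have $\zeta_n\in h^{k_n}J$ with $k_n\to\infty$. For large $n$ and $0\le k\le k_n$, the set $c_n(h^kJ)$ contains both $c_n(h^k\xi)\in W'$ and $c_n(h^{k-k_n}\zeta_n)\notin W$. So $k_n+1$ arcs with disjoint interiors have images of diameter bounded below. This contradicts Theorem~\ref{uniform}.

\subsection{Case II: $w$ comes from a puncture of $S$}
Suppose that $w$ is fixed by $\rho_\infty(\gamma)$, where $\gamma$ generates a maximal parabolic subgroup of $G$. Take $\zeta_n\to\zeta$ with $c_n(\zeta_n)\to z$. Moving $\zeta_n$ slightly, we may assume that $\zeta_n\in\Fix$. By density and \eqref{fix}, we can then perturb $\rho_n$ to be quasi-Fuchsian without changing $\rho_\infty$, $\zeta$ or $z$. Pass to a subsequence and redefine $\Gamma$ and $Z$ accordingly.

Identify $S^1$ with $\mathbb R\cup\{\infty\}$ so that $\gamma t=t+1$ and $0\in\Fix$. Conjugating by a convergent sequence, we may assume that each $\rho_n(\gamma)$ is translation by $1$. Then $w=\infty$, and $c_n\colon\mathbb R\to\mathbb C$ is injective with $c_n(t+1)=c_n(t)+1$. The sequence $c_n(0)$ is bounded.

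\begin{lemma}\label{strip}
For each $H$ there is $H'$ such that, for all $n$ and $t$, $|\im c_n(t)|\le H$ implies $|c_n(t)-t|\le H'$.
\end{lemma}

\begin{proof}
We may assume that $0\le t\le1$ and that $H>|\im c_n(0)|$. Consider an excursion of the arc $c_n([0,t])$ outside the strip $|\im|\le H$. If its ends were more than $1$ apart, it would cross its translate by $1$, contrary to injectivity.

So every closed unit interval between $\re c_n(0)$ and $\re c_n(t)$ contains the real part of a point of the arc lying in the strip. Hence at least $|\re c_n(t)-\re c_n(0)|-2$ of the arcs $c_n([k,k+1])$, $k\in\mathbb Z$, meet the rectangle $[0,1]\times[-H,H]$. Each of them has Euclidean diameter at least $1$, so its $|\cdot|_o$-diameter is bounded below in terms of $H$. Theorem~\ref{uniform} bounds their number.
\end{proof}

Since $z\in\mathbb C$, Lemma~\ref{strip} shows that $\zeta\in\mathbb R$. Take $\xi_k\in\Fix\cap\,\mathbb R$ tending to $\zeta$. The points $y_k=c_\infty(\xi_k)\in\mathbb C$ tend to $\infty$. By Lemma~\ref{strip} and \eqref{fix}, their imaginary parts are unbounded. We may assume that $\im y_k\to+\infty$, the other sign being symmetric.

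Fix $l$ with $\im y_l>\im z$. For large $k$, and then large $n$, the intermediate value theorem gives a point between $\zeta_n$ and $\xi_k$ at which $\im c_n=\im y_l$. By Lemma~\ref{strip}, the values of $c_n$ at these points are bounded. Taking a limit gives $z_l\in\mathbb C$ with $(\zeta,z_l)\in Z$ and $\im z_l=\im y_l$.

Let $y_l'$ be an integer translate of $y_l$ with $|y_l'-z_l|\le1$. Let $p_l$ be the point of upper half-space at height $2$ above $y_l'$. It lies in the convex hull of $c_\infty(S^1)$, and $|z_l-w|_{p_l}$ is bounded below. By Shimizu's lemma, the horosphere at height $2$ is uniformly thick and projects to a properly embedded annulus in $N_\infty$. Since $\im y_l\to\infty$, the images of the $p_l$ leave every compact subset of $N_\infty$. This contradicts Lemma~\ref{bounded}.

The proofs of Proposition~\ref{accidental} and Theorem~\ref{main} are now complete. \qed

\end{document}
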